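\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\dd{\boldsymbol{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\textsc{Inverse spectral problem for ergodic dimer models.}}
\vspace{5mm}

Fock's formula \cite{Fock} inverts the action-angle map of Goncharov and Kenyon \cite{GK}: it expresses periodic weights on a minimal bipartite graph through theta functions of the spectral curve. For an M-curve it gives positive weights, which need not be periodic \cite{BCT,BBS}. The passage from weights to a curve, however, relies on periodicity, since the curve is defined by a finite determinant \cite{KO,GK,GGK}. In this paper we make this passage for stationary ergodic weights. The spectral datum is the surface tension $\sigma$, which for periodic weights satisfies $\det D^2\sigma=\pi^2$ outside finitely many slopes \cite{KOS}. We prove that \textit{this equation, together with a nondegeneracy condition at the corners of the Newton polygon, characterizes Fock's weights among all ergodic weights with bounded logarithms}. We also determine all such surface tensions and all weights having a given one.

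The model for this statement is the description of ergodic finite-gap operators on the line, which follows from Kotani theory \cite{Kot,SY}. In the plane no spectral parameter is given in advance. Our substitute is the observation that $\det D^2\sigma\geq\pi^2$ for all ergodic weights, so that weights giving equality are extremal. Their Euler--Lagrange equation says that edge probabilities are harmonic functions of the slope. The differentials of these functions turn out to be products of Baker--Akhiezer functions.

We first define the surface tension and its curve, and then state and prove the theorem. The appendix contains the basic estimates and the facts we quote about theta functions.

\paragraph{1. Minimal graphs and ergodic weights.}
Let $\Gamma\subset\R^2$ be the $\Z^2$-periodic lift of a minimal bipartite graph on a torus \cite{GK}, for instance the square or hexagonal lattice. We assume that two-valent vertices have been retracted. Edges are oriented from black to white, and $\vec e$ is the vector of the edge $e$. An \textit{angle} is a pair of consecutive edges at a vertex, and has the color of this vertex. It lies in one face, and one zig-zag line passes through it.

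Fix an ergodic action of $\Z^2$ on a standard probability space. A random function of edges, vertices, faces or zig-zag lines is \textit{covariant} if translating its argument is the same as translating the sample point. A \textit{field} is a bounded covariant real function on edges. Put
$$\langle p,\xi\rangle=\E\sum_{e\in\Gamma/\Z^2}p_e\xi_e,\qquad s(p)=\E\sum_{e\in\Gamma/\Z^2}p_e\vec e .$$
We call $s(p)$ the \textit{slope}. A field is a \textit{flow} if its sum at every vertex is $0$, and a \textit{fractional matching} if it is nonnegative and these sums are $1$. A field $\xi$ defines edge weights $e^{\xi_e}$, whose alternating products around faces are the \textit{face weights} $x_f$.

By the ergodic theorem \cite{BD}, a function on vertices or faces with bounded covariant increments of mean zero is almost surely $o(|v|)$ at the position $v$. In particular a flow $r$ has a \textit{potential} on faces, equal to $\pm\det(s(r),v)+o(|v|)$.

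The slopes of fractional matchings fill the Newton polygon $\Delta$. Its $k$-th side in counterclockwise order joins the corners $s_{k-1}$ and $s_k=s_{k-1}+N_ku_k$, with $u_k$ primitive. The zig-zag lines corresponding to this side, oriented along $u_k$, form $N_k$ orbits and are called the \textit{family} $k$. We use the following properties of minimal graphs \cite{GK,Br}, valid on every torus $\Gamma/n\Z^2$.
\begin{enumerate}
\item There is exactly one perfect matching $M_k$ of slope $s_k$.
\item The lines of family $k$ are simple and vertex-disjoint, and their sum as a 1-chain is $M_k-M_{k-1}$.
\item Every perfect matching with slope on side $k$ is $M_{k-1}$ plus some of these lines.
\end{enumerate}
Thus the lines through a vertex belong to different families. Also $\Gamma$ has no closed $M_k$-alternating path, so a face with $2l$ sides has at most $l-1$ of them in $M_k$. By Euler's formula on the torus it has exactly $l-1$.

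\paragraph{2. Surface tension.}
For periodic weights $e^\eta$ the surface tension $\sigma_\eta$ is the Legendre transform of the logarithm of the partition function per unit area of $\eta_e+B\cdot\vec e$, as a function of $B\in\R^2$. For a field $\xi$ let $\xi^{(n)}$ be obtained by repeating periodically its values on the edges with black end in $[0,n)^2$. For $s$ in the interior $\Delta^\circ$ put
$$\sigma_\xi(s)=\lim\E\,\sigma_{\xi^{(n)}}(s).$$
The expectations are bounded, convex in $s$, concave in $\xi$ and $1$-Lipschitz in $\xi$ for the $L^1$ norm. Hence there is a sequence of $n$ along which the limit exists for all $\xi$ and $s$. We fix any such sequence; the results hold for every choice. Being bounded and convex, $\sigma_\xi$ extends continuously to the polygon $\Delta$.

For a zig-zag line $\ell$ let $\kappa(\ell)$ be the average per period of the alternating sum of $\xi$ along $\ell$, which exists by Birkhoff's theorem. The following lemma is proved in appendix A.

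\begin{lemma}
(a) The Monge--Amp\`ere measure of $\sigma_\xi$ on $\Delta^\circ$ is $\pi^2ds+\mu$ with $\mu\geq0$. Moreover $\tr(H^{-1}D^2\sigma_\xi)\geq2$ as a measure, for any continuous positive definite $H(s)$ with $\det H=\pi^2$.

(b) If two fields have the same face weights, their surface tensions differ by an affine function.

(c) For any fractional matching $p$,
$$-\sigma_\xi(s(p))\geq\langle p,\xi-\log p\rangle+\langle1-p,\log(1-p)\rangle .$$

(d) If $\xi=0$ on $M_k$ and the weights of the other edges at each black vertex sum to $1$, then $\sigma_\xi\geq0$.

(e) For $\beta\in\R$, with $\ell$ running over the $N_k$ orbits of family $k$,
$$\max_{0\leq\tau\leq N_k}\bigl(\beta\tau-\sigma_\xi(s_{k-1}+\tau u_k)\bigr)=\langle M_{k-1},\xi\rangle+\E\sum_\ell(\kappa(\ell)+\beta)^+ .$$
\end{lemma}

\paragraph{3. Spectral curve.}
Let $\sigma$ be a continuous convex function on $\Delta$ whose Monge--Amp\`ere measure on $\Delta^\circ$ is $\pi^2ds$ plus $g$ positive atoms, at points $q_1,\ldots,q_g$ called \textit{gaps}. On $U=\Delta^\circ\setminus\{q_j\}$ it is smooth and strictly convex \cite{Fi}. Give $U$ the conformal structure of the metric $D^2\sigma$, as in \cite{KO,ADPZ}, and put $B=\nabla\sigma$. The equation $\det D^2\sigma=\pi^2$ implies that the Laplacian is $\tr((D^2\sigma)^{-1}D^2)$ and that the functions
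$$\zeta_u=B\cdot u+i\pi\det(u,s),\qquad u\in\R^2,$$
are holomorphic. So is $\Phi=B+\pi s\in\R^2=\mathbb{C}$.

The sets $\partial\sigma(s)+\pi s$, $s\in\Delta$, partition the plane, and $s$ depends continuously on the point. Thus $\Phi$ is univalent, and none of the $g+1$ components of the complement to $\Phi(U)$ on the sphere is a point. By Koebe's theorem $U$ is conformally a domain $\Sigma^+$ bounded by a circle $A_0$ corresponding to $\partial\Delta$ and by \textit{inner ovals} $A_1,\ldots,A_g$ corresponding to the gaps. Its double $\Sigma$ is an M-curve of genus $g$, which we call the \textit{spectral curve}.

The slope $s$ is a bounded harmonic function on $\Sigma^+$, equal to $q_j$ on $A_j$. Almost everywhere on $A_0$ it has a radial limit $s^*\in\partial\Delta$, and the conjugate function $B$ has a radial limit in $\partial\sigma(s^*)$. Disjoint radial segments have disjoint images, so $s^*$ weakly preserves the cyclic order.

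Call the corner $s_k$ \textit{nondegenerate} if the frozen region $\partial\sigma(s_k)$ is nonempty and is not a wedge, that is, not a translate of the normal cone of $\Delta$ at $s_k$.

\begin{lemma}
The corner $s_k$ is nondegenerate if and only if $s^*=s_k$ on an open arc. If $\sigma$ is piecewise linear on $\partial\Delta$, all corners are nondegenerate.
\end{lemma}

\noindent\textit{Proof:} Let $v_1,v_2$ be the directions of the sides leaving $s_k$. If the corner is nondegenerate, the boundary of $\partial\sigma(s_k)$ contains an open arc $\gamma$ on which both $B\cdot v_i$ are below their suprema over $\partial\sigma(s_k)$. By monotonicity of $\partial\sigma$, no point near $\gamma$ is a subgradient at another point of these sides. So $\Phi(U)$ contains a one-sided neighborhood of $\gamma+\pi s_k$, which gives the required arc of $A_0$. Conversely, $B$ maps such an arc to the boundary of $\partial\sigma(s_k)$. Both $B\cdot v_i$ are strictly monotone along it by the Hopf lemma, since their conjugates are extremal there. Hence this boundary is not that of a wedge.

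On the set where $s^*$ is inside a linear piece of side $k$, the function $\zeta_{u_k}$ has a constant boundary value. This set has measure zero by the theorem of F. and M. Riesz. So for piecewise linear boundary values $s^*$ takes finitely many values. Their convex hull with the gaps contains $U$, hence every corner is taken on a set of positive measure, and by monotonicity on an arc. $\square$

\medskip
We call $\sigma$ a \textit{finite-gap function of genus $g$} if in addition all corners are nondegenerate. Then $A_0$ consists of maximal open arcs $J_k$ where $s^*=s_k$, and of closed arcs $I_k$, possibly points, lying between $J_{k-1}$ and $J_k$. We have
\begin{equation}\label{rho}
ds^*=\sum_kN_ku_k\,\rho_k,
\end{equation}
where $\rho_k$ is a probability measure on $I_k$. The \textit{spectral data} $(\Sigma,\rho)$ determine $\sigma$ up to an affine function. Indeed, $s$ is the only bounded harmonic function which equals $s^*$ on $A_0$ and is constant with zero flux on every inner oval, and $s$ determines $B$ up to a constant.

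\paragraph{4. General solution.}
Let $\Sigma$ be an M-curve of genus $g$ with disjoint closed arcs $I_k\subset A_0$ placed in cyclic order. Its theta function $\theta$, prime form $E$ and Abel map $A_0\to\R^g/\Z^g$ are recalled in appendix B. Assign covariantly a point $\alpha(\ell)\in I_k$ to every line $\ell$ of family $k$. Fock's discrete Abel map $\dd$ associates divisors to vertices and faces. It is defined up to a constant by
$$\dd(b)-\dd(f)=\alpha(\ell),\qquad \dd(f)-\dd(w)=\alpha(\ell),$$
where $\ell$ passes through the angle of the face $f$ at the black vertex $b$, respectively at the white vertex $w$. Let $t$ be a covariant function on vertices and faces, with values in $\R^g/\Z^g$ and with the same increments as $\dd$. For an edge $e$ lying on lines with points $\alpha,\alpha'$ and separating faces $f,f'$ put
\begin{equation}\label{fock}
K_e=\frac{E(\alpha,\alpha')}{\theta(t(f))\,\theta(t(f'))}.
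\end{equation}
A \textit{Fock field of genus $g$} is a field having the same face weights as $|K_e|$ for some such data.

\begin{theorem}
The surface tension of a field $\xi$ is a finite-gap function of genus $g$ if and only if $\xi$ is a Fock field of genus $g$. In this case its spectral curve is the curve in (\ref{fock}), and $\rho_k$ is the law of $\alpha(\ell)$ averaged over the orbits of family $k$.
\end{theorem}

Any data $(\Sigma,\rho)$ occur for a suitable ergodic action: take independent $\alpha(\ell)$ with laws $\rho_k$, take $t$ uniform at one face, and pass to an ergodic component. Thus every finite-gap function is a surface tension up to an affine function, and (\ref{fock}) lists all the weights producing it.

For the ``only if'' part we put $\sigma=\sigma_\xi$ and proceed in three steps:
\begin{enumerate}
\item we construct a meromorphic differential $\omega_e$ on $\Sigma$ for every edge (section 5);
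\item we show that the alternating products of the $\omega_e$ are the face weights, up to sign (section 6);
\item we find the divisors of the $\omega_e$ (section 7).
\end{enumerate}
The ``if'' part is proved in section 8.

\paragraph{5. Harmonic edge probabilities.}
Call a fractional matching $p$ an \textit{equilibrium} if for every field $\xi'$
\begin{equation}\label{eq}
\sigma_{\xi'}(s(p))\leq\sigma(s(p))-\langle p,\xi'-\xi\rangle .
\end{equation}
Each gap $q_j$ is the slope of an equilibrium. Indeed, the concave $L^1$-Lipschitz functional $\xi'\mapsto\sigma_{\xi'}(q_j)$ has a bounded supergradient $-p$ at $\xi$, and $p\geq0$ by monotonicity. Adding to $\xi$ a covariant function of one end of the edge shows that $p$ is a fractional matching. Adding a linear function of $\vec e$ shows that $s(p)=q_j$.

Now consider the arc $J_{k-1}\cup I_k\cup J_k$. The imaginary part of $\zeta_{u_k}$ is constant and extremal on it. Hence $\beta=B\cdot u_k$ is analytic and strictly monotone along this arc. For almost every point $x$ of the arc, $s^*(x)$ gives the maximum in Lemma 1(e) with $\beta=\beta(x)$. So the corresponding $\tau$ is a subgradient in $\beta$ of the right-hand side. It follows that $\kappa(\ell)+\beta\leq0$ on $J_{k-1}$ and $\kappa(\ell)+\beta\geq0$ on $J_k$ for all lines of family $k$. Define $\alpha(\ell)\in I_k$ by $\beta(\alpha(\ell))=-\kappa(\ell)$ and put
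\begin{equation}\label{Mx}
M(x)=M_{k-1}+\sum_{\alpha(\ell)<x}\ell ,
\end{equation}
the sum being over family $k$. The right-hand side of (e) is differentiable outside a countable set. Therefore for almost every $x$ we have $s(M(x))=s^*(x)$ and $\sigma(s^*(x))=-\langle M(x),\xi\rangle$. The first equality says that $\rho_k$ is the averaged law of $\alpha(\ell)$. The second, together with Lemma 1(c) for $\xi'$, says that $M(x)$ is an equilibrium.

For $y\in\Sigma^+$ let $p_e(y)$ be the bounded harmonic function equal to $M(x)_e$ on $A_0$, and on $A_j$ to the value on $e$ of a chosen equilibrium of slope $q_j$.

\begin{proposition}
For every $y\in\Sigma^+$ the field $p(y)$ is an equilibrium of slope $s(y)$.
\end{proposition}

\noindent\textit{Proof:} It is an average of fractional matchings, and $s(p(y))$ has the same boundary values as $s(y)$. By Lemma 1(a) with $H=D^2\sigma$, the difference $\sigma_{\xi'}-\sigma$ is subharmonic. So
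$$\sigma_{\xi'}(s(y))-\sigma(s(y))+\langle p(y),\xi'-\xi\rangle$$
is a bounded subharmonic function with nonpositive boundary values almost everywhere. Hence it is nonpositive. $\square$

\medskip
Put $\omega_e=2i\,\partial p_e$. By reflection it is a real meromorphic differential on $\Sigma$. Its only poles are simple ones at the points $\alpha,\alpha'$ of the two lines through $e$, so it has $2g$ zeroes. None of them is on $A_0$, by the Hopf lemma, since there $p_e$ takes its extreme values $0$ and $1$. The $\omega_e$ sum to zero at every vertex. They belong to a compact family, parameterized by $\alpha,\alpha'$ and the $g$ values of $p_e$ on the inner ovals.

\paragraph{6. Face weights.}
Near a frozen phase the dimers form a dilute gas of directed paths, and the bounds (c) and (d) of Lemma 1 agree to first order. This recovers $\xi$ from the $\omega_e$.

Fix $x\in J_k$ and a local coordinate which is real on $J_k$ and has positive imaginary part on $\Sigma^+$. For $y=x+i\delta$ we have, uniformly, $p(y)=M_k+\delta\dot p+O(\delta^2)$, where $\dot p_e$ is the value of $\omega_e$ at $x$. Call a flow \textit{positive} if it is nonnegative outside $M_k$. The flow $\dot p$ is positive, and by compactness $|\dot p|$ is bounded away from zero. Put $\Lambda(r)=\langle r,\xi-\log|r|\rangle$.

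Let $\xi'_e=\log|\dot p_e/\dot p_{e'}|$, where $e'$ is the edge of $M_k$ with the same black end as $e$. It satisfies the assumption of Lemma 1(d), so (\ref{eq}) gives
$$-\sigma(s(y))\leq\langle p(y),\xi-\xi'\rangle=\langle M_k,\xi\rangle+\delta\Lambda(\dot p)+O(\delta^2).$$
For any positive flow $r$, Lemma 1(c) applied to $M_k+\delta r$ gives
$$-\sigma(s_k+\delta s(r))\geq\langle M_k,\xi\rangle+\delta\Lambda(r)+O(\delta^2),$$
because the remaining term $-\delta(1+\log\delta)\langle r,1\rangle$ vanishes. The function $B(y)\cdot s-\sigma(s)$ is maximal at $s(y)$. Comparing its values at these two slopes and letting $\delta\to0$, we see that $\dot p$ maximizes $\Lambda(r)+B(x)\cdot s(r)$ among positive flows. We may perturb $\dot p$ by a small multiple of any flow. Therefore
\begin{equation}\label{EL}
\langle r,\log|\dot p|-\xi\rangle=B(x)\cdot s(r)\qquad\text{for every flow }r.
\end{equation}

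Take for $r$ the boundary of an arbitrary bounded covariant function on faces. Its slope is zero, so the alternating product of $|\dot p|$ around $f$ is $x_f$. If $f$ has sides $e_1,\ldots,e_{2l}$, then $\dot p$ is negative on exactly $l-1$ of them. Using a countable dense set of $x$ and analytic continuation, we get almost surely on all of $\Sigma$
\begin{equation}\label{face}
\frac{\omega_{e_1}\omega_{e_3}\cdots\omega_{e_{2l-1}}}{\omega_{e_2}\omega_{e_4}\cdots\omega_{e_{2l}}}=(-1)^{l-1}x_f .
\end{equation}
In the language of \cite{KLRR}, the $\omega_e$ form a family of Coulomb gauges.

For an angle $c$ formed by edges $e,e'$ in counterclockwise order put $m_c=-\omega_{e'}/\omega_e$. This real meromorphic function is nonconstant, since $\omega_e$ and $\omega_{e'}$ have only one common pole. Take in (\ref{EL}) for $r$ the sum of the translates of a line $\ell$ of family $k$. On any of the arcs $J$ we get
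\begin{equation}\label{thouless}
\E\sum_{c\in\ell}\log|m_c|=\pm B\cdot u_k+\mathrm{const}.
\end{equation}
Here and below the sum is over the angles of one fixed color in one period of $\ell$.

\paragraph{7. Divisors.}
We start with a Gauss--Bonnet count.

\begin{lemma}
For almost every $y\in\Sigma^+$ there is a nonrandom sign which almost surely is the sign of $\mathrm{Im}\,m_c(y)$ for all black angles $c$. The numbers $\vartheta_c=|\arg m_c(y)|\in[0,\pi]$ of these angles sum to $\pi$ in every face and to $\pi(\deg b-2)$ at every black vertex $b$. The same holds for white angles.
\end{lemma}

\noindent\textit{Proof:} By Fubini's theorem, for almost every $y$ almost surely no $\omega_e(y)$ vanishes and no $m_c(y)$ is real. The values $\omega_e(y)$ at $b$ are the sides of a closed polygon with exterior angles of size $\pi-\vartheta_c$. These sum to at least $2\pi$, with equality only for a convex polygon. By (\ref{face}) the product of $m_c$ over the black angles of a face is negative. So their $\vartheta_c$ sum to at least $\pi$, with equality only if all their arguments have the same sign.

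Hence the expected sum of $\vartheta_c$ over a fundamental domain is at least $\pi$ times the number of faces and at most $\pi\sum_b(\deg b-2)$. These two numbers coincide by Euler's formula, so all the inequalities are equalities. Black angles with a common vertex or a common face therefore have the same sign. By connectedness all have the same sign, and by ergodicity it is not random. $\square$

\medskip
Let $y\in\Sigma\setminus A_0$. By (\ref{face}) there are integers $a_w,a_b$ such that $\ord_y\omega_e=a_w+a_b$ for every edge $e=bw$. Call $y$ \textit{regular} if $a_w+a_b\geq0$ for all pairs $w,b$, adjacent or not. At a regular point put $D_w(y)=a_w-\min_{w'}a_{w'}$ and $D_b(y)=a_b-\min_{b'}a_{b'}$. These numbers are covariant and nonnegative, and $D_w(y)+D_b(y)\leq\ord_y\omega_e$.

\begin{proposition}
Almost surely every point of $\Sigma\setminus A_0$ is regular, and every $m_c$ maps $\Sigma^+$ into the upper or the lower half-plane.
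\end{proposition}

\noindent\textit{Proof:} \textit{An irregular point gives an interface.} Let $y$ be irregular. Normalize $a$ so that $a_{w_0}<0$ and $a_{b_0}\leq0$ for some $w_0,b_0$, and put $X=\{w:a_w<0\}\cup\{b:a_b>0\}$. All neighbors of a white vertex of $X$ are in $X$. So an edge leaving $X$ has its black end in $X$, and $\omega_e(y)=0$ on it.

The $\omega_e$ sum to zero at a vertex, so their smallest order there is attained at least twice. Hence from a white vertex of $X$ we can follow the edge of $M_k$ and then another edge to a white vertex of $X$. For every $k$ this gives infinite $M_k$-alternating paths from $w_0$ inside $X$. They are simple by section 1. In the same way there are such paths from $b_0$ outside $X$.

Remove from $\Gamma$ the component of $w_0$ in $X$, and let $Y$ be the component of $b_0$ in what remains. Both $Y$ and its complement are infinite and connected. The edges between them are therefore dual to a simple doubly infinite path $\Pi$, which separates $w_0$ from $b_0$. The potential of $\omega_e(y)$, taken in a local coordinate, is constant along $\Pi$. It also equals $\lambda(v)+o(|v|)$, where $\lambda(v)=\pm\det(2i\,\partial s(y),v)$. This asymptotics holds almost surely for all $y$ at once, because the $\omega_e$ are locally equicontinuous. Thus the real linear map $\lambda:\R^2\to\mathbb{C}$ has a kernel. For $y\in\Sigma^+$ this is impossible, since $s$ is a local diffeomorphism. So all nonreal points are regular.

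\textit{The half-plane property.} On $\Sigma^+$ the divisor of $\prod_{c\in\ell}m_c$, for black angles, is $\pm(D_{w+u_k}-D_w)$, and similarly for white angles. By covariance its expectation, as a measure, is zero. The functions $\log|m_c|$ are bounded in $L^1_{\rm loc}$ by compactness. So the left-hand side of (\ref{thouless}) is harmonic on $\Sigma^+$ as a distribution. Near an arc $J$ both sides are smooth and have zero normal derivative. Hence (\ref{thouless}) holds almost everywhere on $\Sigma^+$.

Suppose that the sign in Lemma 3 is not almost everywhere constant. Looking at one $m_c$, we find a small disc bisected by an analytic arc across which the sign changes. The sign is not random, so almost surely all $m_c$ of this color are real on the arc. Then all their moduli are invariant under the Schwarz reflection in it. By (\ref{thouless}) so is $B$, which contradicts its injectivity. This proves the half-plane property.

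Taking harmonic conjugates in (\ref{thouless}) we now get
\begin{equation}\label{rot}
\E\sum_{c\in\ell}\vartheta_c=\pm\pi\det(u_k,s)+\mathrm{const}.
\end{equation}
This affine function of $s$ is positive on $U$, hence also at the gaps.

\textit{The inner ovals.} Let $y\in A_j$ be irregular. In a real coordinate $\lambda$ is a real linear form. It is nonzero. Otherwise $d\Phi(y)=0$, and $\Phi(\Sigma^+)$ would meet every small sector with vertex $\Phi(y)$. But it avoids the convex set $\partial\sigma(q_j)+\pi q_j$, which has positive area and contains $\Phi(y)$.

For every $\varepsilon>0$ the path $\Pi$ avoids the far parts of the two cones $\pm\lambda(v)>\varepsilon|v|$. Either one of them lies on the side of $b_0$, or both lie on the side of $w_0$. Exchanging the colors and changing the sign of $\lambda$ if necessary, we may assume that
\begin{equation}\label{slow}
\lambda(w_n)\leq o(n)
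\end{equation}
along each of the above alternating paths, where $w_0,w_1,\ldots$ are its white vertices.

Choose $k$ so that the minimum of $\lambda$ on $\Delta$ is attained either only at $s_k$, or on the whole side $k$. Build an $M_k$-alternating path in $X$ which, at a black vertex on a line of family $k$, leaves this line whenever it can. Its projection to $\Gamma/\Z^2$ decomposes into simple alternating cycles $C$ and a bounded remainder. Each $M_k+C$ is a perfect matching with slope $s_k+[C]\neq s_k$. Hence $\lambda([C])$ is bounded below by a positive constant, unless $\lambda(u_k)=0$ and $C$ is a reversed zig-zag loop of family $k$. By (\ref{slow}), $\lambda(u_k)=0$ and all but $o(n)$ of the first $n$ steps belong to such loops.

At these steps the path cannot leave the line. So the two edges of the line have smaller order at $y$ than the other edges at the black vertex, and $m_c(y)=1$ for the angle between them. Moreover $\lambda(u_k)=0$ means that $d\zeta_{u_k}(y)=0$. Thus $y$ belongs to a finite nonrandom set, and we may treat it as fixed.

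Define $\vartheta_c(y)$ as the limit along the normal to $A_j$. By Lemma 3 the numbers $\vartheta_c(y)-\E\vartheta_c(y)$ of black angles sum to zero at every black vertex and in every face. They are therefore the increments of a function $h$ on white vertices, and $h(w_n)=o(n)$ by the ergodic theorem. But $\vartheta_c(y)=0$ at all steps on the zig-zag loops. So each loop changes $h$, always in the same direction, by the positive value of (\ref{rot}) at $q_j$. Then $|h(w_n)|$ grows linearly, a contradiction. $\square$

\medskip
We have obtained effective divisors $D_w,D_b$ with $\deg D_w+\deg D_b\leq2g$ for every edge. For a black angle $c$ whose edges end at $w,w'$,
\begin{equation}\label{div}
(m_c)=D_{w'}-D_w+\dd(w')-\dd(w).
\end{equation}
By the half-plane property $m_c$ has no critical points on the ovals, so it maps each oval onto $\R\mathbb{P}^1$. In particular it vanishes somewhere on every inner oval. Hence every $D_w$ meets every inner oval, and the same holds for $D_b$. By the bound on the degrees, $D_w$ consists of exactly one point on each inner oval.

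So $D_w$ is the zero divisor of $\theta(y+t(w))$ for a unique $t(w)\in\R^g/\Z^g$. The function $t$ is covariant. By (\ref{div}) and Abel's theorem it has the same increments as $\dd$, and we extend it accordingly to faces and black vertices. Let $\psi_w$ be the functions (\ref{psi}) of appendix B. By (\ref{div}) the quotients $\omega_e/\psi_w$ at a black vertex $b$ are proportional. Write $\omega_e=K'_e\psi_w\phi_b$ with constants $K'_e$; then $\sum_{e\ni b}K'_e\psi_w=0$.

Such a relation is unique up to a factor. Indeed, the point $\alpha$ of an angle at $b$ is a pole of exactly two of the terms $\psi_w\phi_b$, which fixes the ratio of their coefficients. By Fay's identity (\ref{fay}), $K'$ is proportional to $K$ at every black vertex. Now (\ref{face}) shows that $x_f$ are the face weights of $|K|$. The ``only if'' part of the theorem is proved.

\paragraph{8. Surface tension of Fock's weights.}
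For finitely supported $\rho$, a convex function attached to $(\Sigma,\rho)$ was constructed in \cite{Kr,BBS}, and was identified in \cite{BBS} with a limit of periodic surface tensions. We need arbitrary $\alpha$, and the surface tension of the given field itself. By Lemma 1(b) we may assume $\xi=\log|K|$. Fix a typical sample.

Let $L=Cn$, where the integer $C$ is so large that the lines meeting $[0,n)^2$ represent different classes modulo $L\Z^2$, and at most half of the classes of each family. In family $k$ take $LN_k$ consecutive lines including these, and repeat their points $\alpha$ periodically. Move a bounded number of the points whose lines do not meet the square, inside a slightly larger arc, so that the Abel sum of each family over a period vanishes (appendix B). Keep $t$ unchanged on the square. We obtain $L$-periodic Fock weights $e^\eta$ with $\eta=\xi$ on the square.

Let $p^\eta(y)$, $s^\eta(y)$, $B^\eta(y)$ be their edge probabilities, slope and gradient, described in appendix B. By (\ref{psi}) and (\ref{local}), both $\log|\psi_w(y)|$ and the potential of $p^\eta(y)-M_k$ are, up to a bounded term, sums of a continuous function of $\alpha(\ell)$ over the lines crossed. By Birkhoff's theorem for each family, both are within $o(n)$ of affine functions on $[0,L)^2$, with linear parts depending only on $\rho$. In particular $(s^\eta,B^\eta)$ converges to a limit $(s,B)$ satisfying (\ref{rho}). The convergence is locally uniform up to the boundary, away from the enlarged arcs.

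Let $\tilde\sigma$ be a limit point of $\sigma_\eta$. Then $B(y)\in\partial\tilde\sigma(s(y))$. The points $s(A_j)$ are in $\Delta^\circ$ by the Hopf lemma, as $s$ has zero flux through $A_j$. Outside these points $\det D^2\tilde\sigma=\pi^2$, by weak continuity of the Monge--Amp\`ere measure. The map $\Phi=B+\pi s$ is univalent by Hurwitz's theorem.

The curve $B(A_j)$ is not contained in a line, since no $\zeta_u$ with $u\neq0$ is constant. So $\partial\tilde\sigma(s(A_j))$ has positive area. The open set $\Phi(\Sigma^+)$ avoids its translate by $\pi s(A_j)$, for otherwise $s$ would be constant on an open set. Thus $s$ is a proper injective map of $\Sigma^+$ to $\Delta^\circ\setminus\{s(A_j)\}$, hence a homeomorphism. With Lemma 2 this shows that $\tilde\sigma$ is a finite-gap function with data $(\Sigma,\rho)$.

Cut $[0,L)^2$ into $C^2$ squares of side $n$, the first being $[0,n)^2$. Passing to a subsequence, let $\sigma^i$ be the limit of the surface tension of the periodic repetition of the $i$-th square, and let $\bar\sigma$ be the average of the $\sigma^i$. All of them satisfy the inequality of Lemma 1(a). We claim that $\bar\sigma=\tilde\sigma$.

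Under the Gibbs measure of $\eta$ at $y$, the height function on $[0,L)^2$ is within $o(n)$ of its mean with probability tending to one. So it is within $o(n)$ of a plane corresponding to the slope $s(y)$. Entropy is subadditive over the squares. In each square such configurations can be given a periodic boundary condition by changing $o(n^2)$ edges (appendix A). Therefore $-\tilde\sigma(s(y))\leq-\bar\sigma(s(y))$, and $\bar\sigma-\tilde\sigma$ is a nonpositive subharmonic function.

Next fix $x\in A_0$ between the enlarged arcs $I_k$ and $I_{k+1}$. Form from the $\omega_e(x)$ of $\eta$ the weights satisfying Lemma 1(d), as in section 6. Their logarithms differ from $\eta_e+B^\eta(x)\cdot\vec e$ by $G(w)-G(b)$, with $G=o(n)$ by the estimate for $\log|\psi_w|$. Apply the proofs of Lemma 1(b) and (d) in each square. They bound its surface tension below, up to $o(1)$, by $B^\eta(x)\cdot(s-s_k)$ minus the sum of $\eta$ over $M_k$ per unit area of the square. The average of these affine functions is the supporting plane of $\sigma_\eta$ at $s_k$ with gradient $B^\eta(x)$. At $s^\eta(x+i\delta)$ this plane differs from $\sigma_\eta$ by $O(\delta^2)$, uniformly in $n$. So $\bar\sigma-\tilde\sigma\geq-O(\delta^2)$ at $x+i\delta$, and the Hopf lemma gives $\bar\sigma=\tilde\sigma$.

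The subharmonic functions $\sigma^i-\tilde\sigma$ have zero sum, so they are harmonic. The matrix $(D^2\tilde\sigma)^{-1}D^2\sigma^i$ then has trace $2$ and determinant at least $1$, so it is the identity. Thus $\sigma^1-\tilde\sigma$ is affine. Any subsequence could be used, so almost surely $\sigma_{\xi^{(n)}}\to\tilde\sigma$ modulo affine functions. Taking expectations completes the proof of the theorem.

\paragraph{9. Examples.}
For $g=0$ the oval $A_0$ is the unit circle and (\ref{fock}) gives Kenyon's isoradial weights $|\alpha-\alpha'|$ \cite{Ke}. So ergodic weights with $\mu=0$ and nondegenerate corners are isoradial up to gauge. For periodic weights this is the genus zero theorem of \cite{KO}.

If $\kappa(\ell)$ takes finitely many values, then by Lemmas 1(e) and 2 the condition on the corners can be dropped: $\xi$ is a Fock field if and only if $\mu$ has finite support. We have not determined whether it can be dropped for every field.

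In particular it can be dropped when every translation $u_k$ acts ergodically. Then $\kappa$ and $\alpha$ are nonrandom and periodic, and every translation adds a constant to $t$. So if $\mu$ has $g$ atoms and nothing else, the face weights are quasi-periodic, given by analytic functions on a torus of dimension $g$. If the action is mixing, it has no nonconstant eigenfunctions and $t$ is not random. Hence for mixing weights whose face weights are not deterministic, the support of $\mu$ is always infinite.

\bigskip
\noindent\textbf{\large Appendix}

\paragraph{A. Estimates for the surface tension.}
We use the following facts about periodic weights \cite{KOS,Sh,CKP,Ku}. The equation $\det D^2\sigma=\pi^2$ holds in $\Delta^\circ$ outside a finite set. The number $-\sigma(s)$ is the entropy plus the mean logarithmic weight, per unit area, of the ergodic Gibbs measure of slope $s$. Under this measure a height difference at distance $n$ has Gaussian tails on the scale $\sqrt n$, uniformly in the weights. A height function on a square of side $n$ which is within $o(n)$ of a plane of interior slope can be changed, within distance $o(n)$ of the boundary, to agree there with any other such function.

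\smallskip
\noindent\textit{Proof of Lemma 1.} (a) For periodic weights and constant $H$ the trace inequality follows from the inequality of arithmetic and geometric means. It is linear in $\sigma$, so it passes to expectations and limits. Varying $H$ shows that the absolutely continuous part of $D^2\sigma_\xi$ has determinant at least $\pi^2$. The singular part is nonnegative, and both claims follow.

(b) The difference of the fields is $G(w)-G(b)$, where on $[0,n)^2$ the function $G$ is linear up to $o(n)$. The linear part changes $\sigma$ by a linear function. The rest contributes to every matching the same amount per period, except for $O(n)$ terms of size $o(n)$ along the boundary of the square.

(c) On a finite bipartite graph, the Schrijver--Gurvits inequality \cite{GS} states that for any fractional matching $p$
$$\log Z\geq\sum_e\bigl(p_e\xi_e-p_e\log p_e+(1-p_e)\log(1-p_e)\bigr).$$
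Mixing $p$ with the average of the $M_k$ and using continuity, we may assume that $p$ is bounded away from zero. The potential of $p-\E p$ is $o(n)$ on the square. Multiply it by a cutoff function which changes from $1$ to $0$ within distance $\varepsilon n$ of the boundary, and add the resulting flow to $\E p$. For large $n$ we get an $n$-periodic fractional matching of slope $s(p)$, equal to $p$ outside $O(\varepsilon n^2)$ edges. Apply the inequality to it on large tori, with the weights $\xi^{(n)}_e+B\cdot\vec e$ for all $B$. Then let $n\to\infty$ and $\varepsilon\to0$.

(d) A matching of a torus of side $L$ is $M_k$ plus disjoint alternating cycles. They are not contractible, so each contains one of the $O(L)$ vertices near the boundary of a fundamental square. The total weight of the cycles through a given vertex is at most $1$, being bounded by a return probability of a Markov chain. So $\log Z=O(L)$ and $\sigma\geq0$.

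(e) The lower bound is (c) for $M_{k-1}$ plus the lines with $\kappa(\ell)+\beta>0$. For the upper bound take the Gibbs measure of $\xi^{(n)}$ with slope within $\varepsilon$ of $s_{k-1}+\tau u_k$. Its edge probabilities, averaged over translations, are a convex combination of matchings of $\Gamma/\Z^2$. So dimers outside $M_{k-1}\cup M_k$ have density $O(\varepsilon)$. Cut the lines of family $k$ into segments of $R$ periods. All but a fraction $O(R\varepsilon)$ of them are covered as in $M_{k-1}$ or as in $M_k$. Hence, as $n\to\infty$ and then $\varepsilon\to0$, the entropy is at most $O(1/R)$. The mean logarithmic weight plus $\beta\tau$ is at most $O(1/R)$ plus the right-hand side of (e) with $\kappa$ replaced by the average over a segment. Let $R\to\infty$. $\square$

\paragraph{B. M-curves and theta functions.}
An M-curve of genus $g$ is a compact Riemann surface with an antiholomorphic involution fixing $g+1$ circles $A_0,\ldots,A_g$. They bound a half $\Sigma^+$. Normalize the holomorphic differentials on $A_1,\ldots,A_g$ and put the base point of the Abel map on $A_0$. We do not distinguish points from their Abel images. Then $A_0$ is mapped to $\R^g/\Z^g$, where $\theta$ is positive. The zero divisor of $y\mapsto\theta(y+t)$ has Abel image $\mathrm{const}-t$, and this gives a bijection between $\R^g/\Z^g$ and $A_1\times\cdots\times A_g$. See \cite[Ch.~VI]{Fay} and \cite[\S2]{BCT}.

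Sums of $g$ points of an open arc of $A_0$ cover an open subset of the compact connected group $\R^g/\Z^g$. So sums of a sufficiently large fixed number of them cover the whole group.

The prime form $E(x,y)$ has a simple zero on the diagonal and no other zeroes. We trivialize it along $A_0$ by a fixed coordinate; this choice does not affect face weights. For $g=0$ one has $\theta=1$ and $E(x,y)=x-y$. For $\dd(w)=\sum d_\alpha\alpha$ put
\begin{equation}\label{psi}
\psi_w(y)=\theta(y+t(w))\prod_\alpha E(y,\alpha)^{d_\alpha}.
\end{equation}
Ratios of the $\psi_w$ are meromorphic functions on $\Sigma$. Order $\alpha,\alpha'$ in (\ref{fock}) counterclockwise around the black end of the edge. The generalized Fay identity \cite[Lemma 1]{Fock} says that at every black vertex $b$
\begin{equation}\label{fay}
\sum_{e=bw}K_e\psi_w=0 .
\end{equation}

Suppose now that $\alpha$ and $t$ are $L$-periodic. Then the points $y\in\Sigma^+$ parameterize the liquid ergodic Gibbs measures \cite[\S\S3--4]{BCT}; for $g=0$ see also \cite{Ke,KO}. The gradient $B(y)$ of the surface tension at the corresponding slope is given by $|\psi_{w+Lv}(y)/\psi_w(y)|=e^{LB(y)\cdot v}$ for $v\in\Z^2$. The edge probability $p_e(y)$ is harmonic, is constant on the inner ovals, and is given by (\ref{Mx}) on $A_0$. The differential $\omega_e=2i\,\partial p_e$ has the form $K_e\psi_w\phi_b$, and
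\begin{equation}\label{local}
\pm\pi\,\omega_e=d\log\frac{E(y,\alpha)}{E(y,\alpha')}+\nu(t(f))-\nu(t(f')),
\end{equation}
where $\nu(t)$ is a holomorphic differential depending continuously on $t\in\R^g/\Z^g$.

\end{document}
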